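\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{conj}{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\mass}{\mathbf M}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\set}[1]{\left\{#1\right\}}

\title[Minimal surfaces with convex boundaries]{Topology of stable minimal surfaces with convex boundaries in parallel planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Meeks' conjecture that a convex planar curve, together with convex curves bounding disjoint disks in a parallel plane, spans only minimal surfaces of genus zero. Three such curves can bound an area-minimizing surface of any genus, and three round circles already give a counterexample. For two convex boundary components we show, in every dimension, that a connected stable solution is unique and has convex sections.
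\end{abstract}

\maketitle

\section{Introduction}
A compact two-sided hypersurface $M\subset\R^{n+1}$ is \emph{minimal} if its mean curvature vanishes. It is \emph{stable} if, in addition, the first Dirichlet eigenvalue of $-\cJ$ is nonnegative. Here
$$
\cJ=\Delta_M+|A_M|^2
$$
is the Jacobi operator. We study how far convexity of the boundary controls the topology of $M$.

Shiffman \cite{Shiffman} proved that a minimal annulus in $\R^3$ bounded by convex curves in parallel planes is foliated by convex curves. Meeks and White \cite{MW} showed that there are at most two such annuli with a given boundary. In 1978 Meeks \cite{Meeks} conjectured that two convex curves in parallel planes bound no minimal surface of positive genus. This was confirmed by Schoen \cite{Schoen} when the curves share two vertical planes of symmetry, by Ros \cite{Ros} when one is a vertical translate of the other, and by Traizet \cite{Traizet} when the planes are close. See also \cite{EWW} for embeddedness. Meeks further proposed the following statement for several curves, which is recorded in the list of open problems in \cite{MP}.

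\begin{conj}[Meeks]
Let $\alpha$ be a convex Jordan curve in a plane, and let $\beta_1,\ldots,\beta_k$ be convex Jordan curves that bound pairwise disjoint disks in a parallel plane. Then every compact minimal surface with boundary $\alpha\cup\beta_1\cup\cdots\cup\beta_k$ has genus zero.
\end{conj}

We know of no earlier counterexample. We show that the conjecture fails as soon as $k=2$, even for area-minimizing surfaces, and that no genus bound can replace it. Area is minimized among integral currents, with the $\beta_i$ oriented alike and $\alpha$ oriented oppositely.

\begin{thm}\label{MainThm}
For every $g\geq0$ there are smooth convex Jordan curves $\alpha\subset\set{z=1}$ and $\beta_1,\beta_2\subset\set{z=0}$, the last two bounding disjoint closed disks, so that $\Gamma=\alpha\cup\beta_1\cup\beta_2$ has these properties:
\begin{enumerate}
\item Every area-minimizing surface with boundary $\Gamma$ is smooth, embedded, connected and of genus exactly $g$;
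\item For each $0\leq j\leq g$, $\Gamma$ bounds at least $\binom{g+1}{j+1}$ connected, embedded, stable minimal surfaces of genus $j$.
\end{enumerate}
Both properties persist under small smooth perturbations of the curves within their planes. In particular, the curves may be taken real analytic and of positive curvature.
\end{thm}

These curves are long and thin. A different construction gives counterexamples made of circles, for every $k\geq2$.

\begin{thm}\label{CircleThm}
For every $k\geq2$ there are round circles $\alpha,\beta_1,\ldots,\beta_k$, placed as in the conjecture, so that every area-minimizing surface they bound is smooth, embedded, connected and of genus at least $k-1$.
\end{thm}

Among stable surfaces, three is the least possible number of boundary components for such examples. Indeed, for two components we extend the theorems of Shiffman and Meeks--White to stable hypersurfaces of any dimension, with no assumption on the topology.

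\begin{thm}\label{TwoThm}
Let $n\geq2$, and let $\alpha$ and $\beta$ bound smooth bounded convex domains in distinct horizontal hyperplanes of $\R^{n+1}$. Let $M$ be a smooth, compact, connected, embedded, stable minimal hypersurface with boundary $\alpha\cup\beta$. Then:
\begin{enumerate}
\item The horizontal sections of $M$ are transverse and convex, and so $M$ is diffeomorphic to $\mathbb S^{n-1}\times[0,1]$;
\item Every smooth, compact, connected minimal hypersurface with the same boundary lies in the closed region enclosed by $M$ and the two convex domains.
\end{enumerate}
In particular, there is at most one such $M$.
\end{thm}

We make no claim about the topology of unstable surfaces when $k=1$.

Our partial order follows the one in Bernstein and Wang's proof of topological uniqueness for self-expanders \cite{BW}. They order the solutions with a given boundary at infinity by inclusion of the regions they bound. They then place stable solutions above and below any two solutions, and determine the topology by moving monotonically toward the greatest one. We use this order for boundaries in parallel planes, although we need neither their theorems nor the mean curvature flow. Theorem \ref{TwoThm} says that, for two components, a connected stable solution must be the greatest element. For three components, the stable solutions can contain an ordered copy of the nonempty subsets of $\set{1,\ldots,g+1}$. The order also gives the exact genus, because it forces the pieces that carry the topology to be graphs.

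Several other ideas are borrowed. Almgren and Thurston \cite{AT} forced large genus by means of long, nearly parallel boundary arcs. Comparing a minimizer with its translates goes back to Moser \cite{Moser} and Bangert \cite{Bangert}, and the graphs that result are of the type studied by Jenkins and Serrin \cite{JS}. The two-point function used for Theorem \ref{TwoThm} is in the spirit of Andrews \cite{Andrews}, Brendle \cite{Brendle} and Weinkove \cite{Weinkove}. For earlier work on convex level sets in higher dimensions, see Korevaar \cite{Korevaar}.

Section \ref{NotationSec} sets up the variational problem, and Section \ref{OrderSec} develops the partial order. In Section \ref{SliceSec} we construct a family of planar problems whose solution switches many times. In Section \ref{LongSec} we use these as the cross-sections of long convex boundaries. Section \ref{CircleSec} treats nearly tangent circles, and Section \ref{TwoPointSec} treats the two-point function. The three theorems are deduced in Section \ref{ProofSec}.

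\section{Background and notation}\label{NotationSec}

\subsection{Regions in a slab}
Use coordinates $(x,y,z)$ on $\R^3$ and let $S=\R^2\times(0,h)$. A \emph{datum} is a triple $(D^+,D^-,f)$. Here $D^\pm\subset\R^2$ are open sets with smooth boundary on which $x$ is bounded, and $f\geq0$ is a smooth bounded function on $S$ that vanishes within some fixed distance of $\partial S$. Set
$$
\Gamma=(\partial D^+\times\set{h})\cup(\partial D^-\times\set{0}).
$$
A \emph{region} is a set $E\subset S$ of locally finite perimeter on which $x$ is bounded. If $D^\pm$ are bounded, we call the datum \emph{bounded} and require regions to be bounded too. Regions are identified up to null sets. Define
$$
\hat E=E\cup(D^+\times[h,\infty))\cup(D^-\times(-\infty,0]),
$$
and let $T_E$ be the restriction to $\bar S$ of the current $\partial[\![\hat E]\!]$. This current has multiplicity one and boundary $\Gamma$. It consists of the boundary of $E$ inside $S$, together with the flat pieces where the traces of $E$ differ from $D^\pm$. Put
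$$
\cA(E;U)=\|T_E\|(U)+\int_{E\cap U}f.
$$
We call $E$ a \emph{minimizer} if $\cA(E;U)\leq\cA(E';U)$ whenever $U\subset\R^3$ is bounded and open and $E\triangle E'\Subset U$. We then write $M_E=\spt T_E$.

Suppose the datum is bounded. Cutting off a nontrivial part of $E$ by a vertical half-space that contains $\Gamma$ strictly decreases $\cA$. Hence minimizers exist by the direct method, and they lie over the convex hull of $D^+\cup D^-$.

\subsection{Regularity}
We use the theorem of Hardt and Simon \cite{HS} in the following form. Let $T$ be an area-minimizing integral $2$-current in an open subset of $\R^3$ whose boundary is a smooth embedded curve of multiplicity one. Near a boundary point, either $T$ is a smooth surface with boundary and has multiplicity one, or $\spt T$ is a smooth minimal surface through the curve. In the second case $T$ has multiplicities $m$ and $m+1$ on the two sides of the curve, for some $m\geq1$.

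\begin{lem}\label{RegLem}
The following hold.
\begin{enumerate}
\item If $E$ is a minimizer, then $M_E$ is a smooth, embedded, oriented surface with boundary $\Gamma$. If it misses $\spt f$, then it is minimal and stable.
\item For a bounded datum with $f=0$, the area-minimizing currents with boundary $\Gamma$ are exactly the $T_E$ with $E$ a minimizer.
\item Suppose data converge locally smoothly, with uniform bounds on $x$ and on the distance from $\spt f$ to $\partial S$. Let $E_i$ be minimizers for them on which $x$ is uniformly bounded. Then a subsequence converges in $L^1_{loc}$ to a minimizer $E$, and $M_{E_i}\to M_E$ locally smoothly up to the boundary.
\end{enumerate}
\end{lem}

\begin{proof}
A competing current has the form $T_E+\partial[\![u]\!]$, where $u$ is an integer valued $BV$ function of compact support. Nearest point projection onto $\bar S$ replaces $u$ by $u\mathbf 1_S$ and does not increase mass. Neither does truncating $\mathbf 1_E+u$ at $0$ and $1$. Thus $T_E$ is area-minimizing in every ball that is centered in $\bar S$ and misses $\spt f$. Conversely, for a bounded datum an area-minimizing current lies in $\bar S$ by the convex hull property. By the coarea formula, a nontrivial truncation would strictly decrease its mass. This gives (2).

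Interior regularity is standard \cite{Maggi,Simon}. The second alternative of Hardt and Simon cannot occur, because $T_E$ has multiplicity one. This gives (1). In (3), the usual compactness theorem yields a minimizer $E$ with $\|T_{E_i}\|\to\|T_E\|$. As $M_E$ is smooth and has multiplicity one, Allard's interior and boundary theorems \cite{Allard1,Allard2} and Schauder estimates make the convergence smooth.
\end{proof}

\subsection{Slices and excess}
The same definitions apply one dimension lower, in the $(x,z)$-plane, with $D^\pm$ finite unions of bounded intervals. For a bounded planar region $F$ we write the functional as
$$
\ell(F)=\mass(T_F)+\int_Ff.
$$
The endpoints of the intervals carry signs, which alternate around the boundary of the strip. By \cite[4.2.25]{Federer}, $T_F$ decomposes without cancellation into closed loops and paths that join the positive endpoints to the negative ones. The paths determine a \emph{matching} of the endpoints. The mass of $T_F$ is at least the total length of the straight segments of this matching, with equality only if $T_F$ is their sum.

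For a datum in $\R^3$, let $\ell_y$ be the functional of the slice at $y$, and let $\mu(y)$ be its minimum. Let $E_y$ denote the slice of a region $E$, and let $C(F)=\set{(x,y,z):(x,z)\in F}$. The \emph{excess} of $E$ over a bounded interval $J$ is
\begin{equation}\label{ExcessEqn}
\cE(E;J)=\cA(E;\set{y\in J})-\int_J\mu\,dy\ \geq\ \int_J\big(\ell_y(E_y)-\mu(y)\big)\,dy\ \geq\ 0.
\end{equation}
The first inequality is the coarea formula, and equality forces $E_y$ to be independent of $y\in J$. The excess extends to a measure on $\R$, and we set $\cE(E)=\cE(E;\R)$.

Let $E$ be a minimizer and $E'$ any region. Replacing $E$ by $E'$ between two slices gives, for almost all $y_1<y_2$,
\begin{equation}\label{PasteEqn}
\cE(E;(y_1,y_2))\leq\cE(E';(y_1,y_2))+|E_{y_1}\triangle E'_{y_1}|+|E_{y_2}\triangle E'_{y_2}|.
\end{equation}

\section{Partial ordering of minimizers}\label{OrderSec}
We order regions by inclusion. For sets $X,Y$ of locally finite perimeter, the perimeter measures satisfy
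\begin{equation}\label{LatticeEqn}
|D\mathbf 1_{X\cap Y}|+|D\mathbf 1_{X\cup Y}|\leq|D\mathbf 1_X|+|D\mathbf 1_Y|.
\end{equation}
The first consequence plays the role of \cite[Section 4]{BW}. It holds both in $\R^3$ and for the planar problem.

\begin{prop}\label{OrderProp}
Let $E_1,E_2$ be minimizers for bounded data with $D_1^\pm\subset D_2^\pm$ and $f_1\geq f_2$. Then $E_1\cap E_2$ is a minimizer for the first datum and $E_1\cup E_2$ is one for the second. Each datum has a greatest minimizer, and that of the first is contained in that of the second.
\end{prop}

\begin{proof}
Apply \eqref{LatticeEqn} to $\hat E_1$ and $\hat E_2$, and use $f_1\geq f_2$. This gives
$$
\cA_1(E_1\cap E_2)+\cA_2(E_1\cup E_2)\leq\cA_1(E_1)+\cA_2(E_2),
$$
which proves the first assertion. By compactness there is a minimizer of largest volume. The first assertion shows that it contains every minimizer for the same datum or for a smaller one.
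\end{proof}

We next classify minimizers for data that are, or are nearly, independent of $y$.

\begin{defn}
A planar datum with $f=0$ is a \emph{transition} if it has exactly two minimizers $F_-\subset F_+$ and:
\begin{itemize}
\item $V=F_+\setminus F_-$ is an open convex polygon;
\item four of the endpoints divide $\partial V$ into four segments, which belong alternately to $T_{F_-}$ and to $T_{F_+}$;
\item any other segment of $T_{F_\pm}$ is common to both and is disjoint from $\bar V$.
\end{itemize}
\end{defn}

\begin{prop}\label{CylinderProp}
Let $E$ be a minimizer.
\begin{enumerate}
\item Suppose the datum is independent of $y$ on each of $\set{y>R}$ and $\set{y<-R}$, and a single region $F$ is the unique minimizer of every $\ell_y$. Then $E=C(F)$.
\item Suppose the datum is independent of $y$, its slice is a transition, and $E\neq C(F_\pm)$. Then $\cE(E)=\cE_0$, where $\cE_0\in(0,\infty)$ depends only on the datum. The zeros of $\nabla^{M_E}y$ form a finite subset of the interior of $M_E$, and their indices sum to $-1$.
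\end{enumerate}
\end{prop}

\begin{proof}
In both cases, comparison with a cylinder in \eqref{PasteEqn} gives $\cE(E)<\infty$.

In case (1), \eqref{ExcessEqn} provides slices tending to each of $\pm\infty$ along which $\ell_y(E_y)-\mu(y)\to0$. By compactness in $BV$, lower semicontinuity and uniqueness, these slices converge to $F$ in $L^1$. Now \eqref{PasteEqn} with $E'=C(F)$ gives $\cE(E)=0$, so $E=C(F)$.

In case (2), let $E^s=E+(0,s,0)$. Any subsequential limit of $E^s$ as $s\to\pm\infty$ has zero excess, and so it is $C(F_-)$ or $C(F_+)$. Since $|E\cap\set{s<y<s+1}|$ is continuous in $s$, the region $E$ has a single limit at each end. The convergence is smooth by Lemma \ref{RegLem}. If the two limits agree, then \eqref{PasteEqn} shows as before that $E$ is a cylinder. So, after a reflection, $E$ belongs to the class $\cK$ of regions of finite excess that tend to $C(F_\pm)$ as $y\to\pm\infty$, in the sense of $L^1_{loc}$ convergence of translates.

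By \eqref{PasteEqn}, $\cE(E)=\cE_0:=\inf_\cK\cE$. This number is positive because $E$ is not a cylinder. Conversely, any element of $\cK$ with excess $\cE_0$ is a minimizer.

By \eqref{LatticeEqn},
$$
\cE(E\cap C(F_-))+\cE(E\cup C(F_-))\leq\cE_0.
$$
As $E\cup C(F_-)\in\cK$, the first term vanishes, and so $C(F_-)\subset E$. In the same way $E\subset C(F_+)$. Thus $M_E$ consists of the strips over the common segments and a surface $M^*\subset C(\bar V)$ bounded by four lines.

At each end, $M^*$ is asymptotic to two strips, and together these four strips connect the four lines. There are no closed components, so $M^*$ is connected. The lines are not coplanar, so the strong maximum principle puts the interior of $M^*$ in the open prism $C(V)$.

We now compare $E$ with $E^s$ for $s>0$. Both $E\cap E^s$ and $E\cup E^s$ lie in $\cK$, so by \eqref{LatticeEqn} both have excess $\cE_0$. Hence the previous two paragraphs apply to $E\cap E^s$. Its boundary in $C(V)$ is a connected, properly embedded, real analytic surface that lies in the union of $M^*$ and its translate. It shares an open subset with one of these two surfaces, and so it coincides with the interior of that one. Therefore $E\subset E^s$ or $E^s\subset E$. Iterating the first inclusion would give $E\subset C(F_-)$. Thus $E^s\subset E$ for all $s>0$.

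It follows that the $y$-component of the outward normal of $E$ is nonpositive on $M^*$. It is a nonzero Jacobi field, so it is negative in the interior. Each line in $C(V)$ parallel to the $y$-axis therefore meets $M^*$ transversally and, in view of the limits at the two ends, exactly once. The interior of $M^*$ is thus a graph over $V$.

Consequently, for large $R$, the surface $M^*\cap\set{|y|\leq R}$ is a disk, and it contains all zeros of $\nabla y$ in its interior. The zeros are isolated because $y$ is harmonic. The bottom level $\set{y=-R}$ of this disk consists of two arcs, and $y$ has no critical points on the four sides. By Morse theory, the indices sum to $1-2=-1$.
\end{proof}

\section{A family of cross-sections}\label{SliceSec}
Here and in Section \ref{LongSec} we take $h=1$ and fix an integer $m\geq1$. For $|t|\leq1$ let $w(t)=5-\frac92t^2$ and
$$
I_0(t)=(t,\,t+w(t)),\qquad I_2(t)=(0,\,w(t)).
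$$
Let $Q(t)$ be the parallelogram with top side $I_0(t)\times\set{1}$ and bottom side $I_2(t)\times\set{0}$. Let $V(t)$ be the triangle with vertices $(t,1)$, $(-\frac34,0)$ and $(0,0)$, and put $P(t)=Q(t)\cup V(t)$.

The function
$$
\varphi(t)=\sqrt{1+t^2}-\sqrt{1+(t+\tfrac34)^2}
$$
satisfies $\varphi(0)=-\frac14$ and $\varphi''(0)=1-\frac{64}{125}>0$. Fix $\delta\in(0,\frac1{10})$ so that, for $|t|\leq\delta$, we have $\varphi''>0$ and $|\varphi+\frac14|<\frac1{10}$, and the open triangles $V(t)$ contain a common closed disk. Let $f_0\geq0$ be a smooth nonzero function supported in this disk.

Choose a smooth function $\omega$ on $[-\delta,\delta]$ that is negative at $\pm\delta$ and has exactly $2m$ zeros, all simple. Let $U_1,\ldots,U_m$ be the components of $\set{\omega>0}$. For $|t|\leq\delta$ set
$$
q(t)=\tfrac12\left(\epsilon\,\omega(t)-\varphi(t)-\tfrac34\right),\qquad I_1(t)=(-\tfrac34,\,q(t)),
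$$
and let $I_1(t)=\emptyset$ otherwise. For small $\epsilon>0$ we have $|q+\frac14|<\frac1{10}$ and $q''<0$. This is the point of the construction: since $\varphi$ is strictly convex, $q$ can carry any number of oscillations and remain concave.

Choose smooth functions $0\leq\chi_i\leq1$ with pairwise disjoint compact supports in $(-\delta,\delta)$ and with $\chi_i=1$ on $\bar U_i$. For nonempty $\Lambda\subset\set{1,\ldots,m}$ put $\chi_\Lambda=\sum_{i\notin\Lambda}\chi_i$, and consider the planar data
\begin{equation}\label{SliceData}
\big(I_0(t),\ I_1(t)\cup I_2(t),\ \chi_\Lambda(t)f_0\big),\qquad|t|\leq1.
\end{equation}
The equation $w(t)=\sqrt{1+t^2}$ has a single positive root $t_*$, and $\delta<t_*<1$. Let
$$
\cT=\set{\pm t_*}\cup\bigcup_{i\in\Lambda}\partial U_i.
$$

\begin{prop}\label{SliceProp}
For $\epsilon$ sufficiently small, the following hold.
\begin{enumerate}
\item For $t\notin\cT$, the datum \eqref{SliceData} has the unique minimizer
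$$
F(t)=\begin{cases}\emptyset&\text{if }|t|>t_*,\\ P(t)&\text{if $t\in U_i$ for some $i\in\Lambda$},\\ Q(t)&\text{otherwise.}\end{cases}
$$
\item For $t\in\cT$, the datum is a transition between the two one-sided limits of $F$.
\item $F(\pm\delta)$ remains the unique minimizer if $I_1$ is replaced by a subinterval, possibly empty. The same holds for $F(\pm1)$ if $I_0$ and $I_2$ are so replaced.
\end{enumerate}
\end{prop}

\begin{proof}
When $I_1$ is empty there are two matchings. They are realized by $\emptyset$ and $Q(t)$, and their lengths are $2w(t)$ and $2\sqrt{1+t^2}$. This settles $|t|>\delta$.

For $|t|\leq\delta$ we have
\begin{align*}
\mass(T_Q)&=2\sqrt{1+t^2}+q+\tfrac34,\\
\mass(T_P)&=\sqrt{1+t^2}+\sqrt{1+(t+\tfrac34)^2}-q.
\end{align*}
Both are less than $3$, and
\begin{equation}\label{DiffEqn}
\mass(T_Q)-\mass(T_P)=\varphi+2q+\tfrac34=\epsilon\,\omega(t).
\end{equation}
A matching that does not join the right endpoints of $I_0$ and $I_2$ has length greater than $4$. The only remaining matchings are those of $Q$ and $P$. This proves (1) and (2) wherever $\chi_\Lambda=0$. As $f_0$ vanishes on $Q$, it also proves (1) wherever $\omega<0$.

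It remains to treat $t\in\bar U_i$ with $i\notin\Lambda$. Put $\kappa=\epsilon\omega(t)\geq0$, and suppose that
$$
\mass(T_F)+\int_Ff_0\leq\mass(T_Q).
$$
If the paths of $T_F$ have the matching of $Q$, then $F=Q$. Otherwise they have the matching of $P$. Then \eqref{DiffEqn} gives $\int_Ff_0\leq\kappa$ and $\mass(T_F)\leq\mass(T_P)+\kappa$. Each path therefore stays within distance $C\sqrt\kappa$ of its segment, and the loops have total length at most $\kappa$. Comparing winding numbers gives $|F\triangle P|\leq C\sqrt\kappa$. As $\spt f_0\subset P$, we obtain $\int f_0\leq\kappa+C\sqrt\kappa$, which is false for small $\epsilon$.

For (3), note that $Q(\pm\delta)$ is the unique minimizer both with the full interval $I_1$ and with $I_1$ removed. By Proposition \ref{OrderProp}, a minimizer for an intermediate datum contains $Q$ and is contained in $Q$. Likewise, at $t=\pm1$ a minimizer for a smaller datum is contained in $\emptyset$.
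\end{proof}

\section{Long convex boundaries}\label{LongSec}
Fix $\epsilon$ as in Proposition \ref{SliceProp}. For large $L$, consider the interiors of the three sets
$$
\set{(x,y):|y|\leq L,\ x\in I_i(y/L)},\qquad i=0,1,2.
$$
They are convex, because the left endpoint of each $I_i$ is affine and the right endpoint is concave. Round off each of them within distance $1$ of its two ends to obtain smooth convex subdomains $D_i^L$. Do this so that $y$ has exactly two critical points on $\partial D_i^L$, both nondegenerate, and so that the curvature of $\partial D_i^L$ and its derivatives are bounded independently of $L$. Let $\alpha=\partial D_0^L\times\set{1}$ and $\beta_i=\partial D_i^L\times\set{0}$ for $i=1,2$. We study the datum
\begin{equation}\label{LongData}
\big(D_0^L,\ D_1^L\cup D_2^L,\ f_\Lambda\big),\qquad f_\Lambda(x,y,z)=\chi_\Lambda(y/L)f_0(x,z).
\end{equation}
Fix $t_i\in U_i$ and $(x_0,z_0)\in\spt f_0$, and let $p_i=(x_0,Lt_i,z_0)$.

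\begin{prop}\label{LongProp}
For $L$ sufficiently large, every minimizer $E$ for \eqref{LongData} satisfies:
\begin{enumerate}
\item $M_E$ misses $\spt f_\Lambda$ and the points $p_i$, and $p_i$ lies inside $E$ exactly when $i\in\Lambda$;
\item $M_E$ is connected and has genus $|\Lambda|-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take any sequence $L\to\infty$ and minimizers $E_L$, with surfaces $M_L$. It suffices to prove the conclusions along a subsequence, so we pass to subsequences freely.

\emph{Step 1: limits.} Suppose $|y_L|\leq L$ and $y_L/L\to t$. Translate by $-y_L$ in the $y$-direction. By Lemma \ref{RegLem}, the translates converge smoothly to a minimizer, which we call the limit at $y_L$. If $t\notin\set{\pm\delta,\pm1}$, every slice of the limiting datum is \eqref{SliceData}. For the four remaining values of $t$, the slices are as in Proposition \ref{SliceProp}(3), and they are constant for $y$ near $+\infty$ and for $y$ near $-\infty$.

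By Proposition \ref{CylinderProp}(1), the limit is $C(F(t))$ whenever $t\notin\cT$. Its surface consists of planar pieces parallel to the $y$-axis. This has three consequences.

First, (1) holds, because $F(t)=Q(t)$ on $\spt\chi_\Lambda$, while $F(t_i)=P(t_i)$ for $i\in\Lambda$. In particular $M_L$ is minimal and has no closed components. Second, for $i\in\Lambda$ the two slanted sides of $P(t_i)$ show that $\alpha$ is joined in $M_L$ to both $\beta_1$ and $\beta_2$. So $M_L$ is connected. Third, near the two critical points of $y$ on each boundary curve, $M_L$ is $C^1$ close to the flat domain bounded by that curve. Thus $y$ increases into $M_L$ at the three boundary minima and decreases into $M_L$ at the three boundary maxima. Morse theory for surfaces with boundary now gives
\begin{equation}\label{EulerEqn}
\chi(M_L)=3+\sum_{\nabla y(p)=0}\operatorname{ind}_p\nabla y.
\end{equation}

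\emph{Step 2: each transition occurs.} Fix $t\in\cT$. For $\tau$ near $t$, let $F_-(\tau)\subset F_+(\tau)$ be the two families of regions between which $F$ switches. Choose an interval $J$ about $t$ whose closure misses $\spt\chi_\Lambda$, the points $\pm\delta,\pm1$ and the rest of $\cT$. Take it so short that $|F_-(\tau)|<c<|F_+(\tau)|$ on $\bar J$ for some constant $c$.

By Step 1 at the endpoints of $LJ$, and by continuity, there is $y_L(t)\in LJ$ with
$$
|E_L\cap\set{y_L(t)<y<y_L(t)+1}|=c.
$$
The limit $E^*$ at $y_L(t)$ is then none of the cylinders $C(F_\pm(\tau))$. Hence $y_L(t)/L\to t$, and Proposition \ref{CylinderProp}(2) applies to $E^*$. Let $\cE_0>0$ be its excess.

\emph{Step 3: each transition occurs only once.} We claim that
\begin{equation}\label{UpperEqn}
\limsup_{L\to\infty}\cE(E_L;LJ)\leq\cE_0.
\end{equation}
Fix a large $R$. Define a region $E'$ near $\set{y\in LJ}$ as follows. For $|y-Lt|>R$ its slice is $F(y/L)$. For $|y-Lt|<R$ it is the translate of $E^*$ by $Lt$, reflected if necessary so that its ends agree with the one-sided limits of $F$.

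The slanted walls of the outer parts of $E'$ are graphs $x=x(y,z)$ with $\partial_yx=O(L^{-1})$, and every slice there minimizes. These parts have excess $O(L\cdot L^{-2})$. In the middle part the datum converges to that of $E^*$, so the excess there is at most $\cE_0+o(1)$. The two interfaces $\set{y=Lt\pm R}$ contribute $\eta(R)+o(1)$, where $\eta(R)\to0$ as $R\to\infty$. Near the endpoints of $LJ$, the slices of $E_L$ and $E'$ differ in area by $o(1)$, by Step 1. Applying \eqref{PasteEqn} and letting first $L\to\infty$ and then $R\to\infty$ proves \eqref{UpperEqn}.

Suppose now that there are zeros of $\nabla y$ on $M_L$ at levels $y_L'$ with $|y_L'-y_L(t)|\to\infty$ for every $t\in\cT$. The limit at $y'_L$ has a zero of $\nabla y$, so it is not a cylinder. Hence $y_L'/L$ converges to some $t\in\cT$, and the limit has excess $\cE_0$ by Proposition \ref{CylinderProp}(2). The limits at $y_L'$ and at $y_L(t)$ come from disjoint parts of $LJ$. Thus $\liminf\cE(E_L;LJ)\geq2\cE_0$, contradicting \eqref{UpperEqn}.

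All zeros of $\nabla y$ therefore lie within bounded distance of the levels $y_L(t)$. By smooth convergence and Proposition \ref{CylinderProp}(2), each $t\in\cT$ contributes $-1$ to \eqref{EulerEqn}. Hence
$$
\chi(M_L)=3-|\cT|=1-2|\Lambda|.
$$
A connected orientable surface with three boundary components and this Euler characteristic has genus $|\Lambda|-1$.
\end{proof}

\section{Nearly tangent circles}\label{CircleSec}
Fix $k\geq2$. For $d\geq0$ and $1\leq j\leq k$, let $B_j$ be the open unit disk centered at $(j(2+d),0)$, and let $\beta_j=\partial B_j\times\set{0}$. Fix a large round disk $D^+\subset\set{y>\frac12}$ that meets every $B_j$ when $d=0$. Fix points $a_j$ in these intersections. For $1\leq j<k$ put
$$
x_j=(j+\tfrac12)(2+d),\qquad b_j=(x_j,\tfrac14),\qquad c_j=(x_j,0,0).
$$
We consider the datum $(D^+,D^-,0)$ with $D^-=\bigcup_jB_j$.

\begin{prop}\label{CircleProp}
For every sufficiently small $h\in(0,\frac14)$ there is $d(h)>0$ so that, if $0<d<d(h)$, every minimizer $E$ satisfies:
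\begin{enumerate}
\item $M_E$ misses the vertical lines through the $a_j$ and the $b_j$;
\item $\beta_j$ and $\beta_{j+1}$ are joined by a path in $M_E$ that lies in the ball of radius $h/2$ about $c_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\rho>0$ so that, for all small $d$, the disks of radius $\rho$ about the $a_j$ lie in $D^+\cap D^-$, and those about the $b_j$ miss the closure of $D^+\cup D^-$. The competitor $(D^+\cap D^-)\times(0,h)$ shows that
$$
\operatorname{Area}(M_E)\leq|D^+\triangle D^-|+Ch.
$$
Every vertical line over $D^+\triangle D^-$ meets $M_E$. So the part of $M_E$ over the small disks has area at most $Ch$. Fix $h$ with $Ch<\pi\rho^2$. Then (1) follows from the monotonicity formula.

Suppose (2) fails for some $j$ along a sequence $d\to0$. Translate so that $c_j$ is the origin, and let $U$ be the ball of radius $h/2$. Away from the limiting circles, the surfaces subconverge to a minimal surface $M_0$.

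We first observe that $M_0$ misses the plane $\set{z=0}$. Otherwise, by the strong maximum principle, it would contain a component of the complement of the circles in that plane. The unbounded component is excluded because $M_0$ is bounded. The disks $B_i$ are excluded by the area bound over the small disks.

Let $T^1_d$ and $T^2_d$ be the components of $M_E\cap U$ that contain the arcs $\beta_j\cap U$ and $\beta_{j+1}\cap U$. By assumption they are distinct. Each of them, and their sum, is area-minimizing in $U$. They subconverge, as currents and as varifolds, to area-minimizing currents $T^1$ and $T^2$, each bounded by one circular arc through the origin.

Apply the theorem of Hardt and Simon to $T^i$ at the origin. In the second alternative, $\spt T^i$ would be a minimal surface touching $\set{z=0}$ from above. It would then be flat, which we have excluded. So $T^i$ is a smooth surface with boundary near the origin, and $z>0$ in its interior. By the Hopf lemma, its inward conormal $\eta_i$ at the origin has positive $z$-component. In particular $\eta_1+\eta_2\neq0$.

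Now dilate about the origin by factors that tend to infinity sufficiently slowly as $d\to0$. The dilated $T_d^i$ converge as varifolds to two half-planes with a common edge and with conormals $\eta_1,\eta_2$. Their sum is not stationary. Hence some diffeomorphism $\Phi$, compactly supported in the unit ball, strictly decreases the sum of their areas.

Let $T$ be the dilation of $T_d^1+T_d^2$. Its two boundary arcs converge to the common edge with opposite orientations. Let $Z$ be the flat strip between them, oriented so that $\partial(T+Z)=0$ in the unit ball. The area of $Z$ in that ball tends to zero. For small $d$, the current $\Phi_\#(T+Z)-Z$ is therefore a competitor for $T$ with smaller mass. This contradiction proves (2).
\end{proof}

\section{A two-point function}\label{TwoPointSec}
Let $M\subset\R^{n+1}$ be as in Theorem \ref{TwoThm}, with boundary in $\set{z=0}\cup\set{z=h}$, where $z=x_{n+1}$. Let $M'$ be any smooth, compact, connected minimal hypersurface with the same boundary. By the maximum principle and the Hopf lemma, the interiors of $M$ and $M'$ lie in the open slab, and both meet its boundary transversally.

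Let $\nu$ be the unit normal of $M$ that points out of the enclosed region, and write $A(X,Y)=d\nu(X)\cdot Y$. Define
$$
v(p)=\max\set{(p'-p)\cdot\nu(p):p'\in M',\ z(p')=z(p)},\qquad p\in M.
$$
This function is upper semicontinuous. Along $\partial M$, the horizontal part of $\nu$ is an outward normal of the convex boundary, so $v=0$ there. Let $\zeta$ be a first Dirichlet eigenfunction of $\cJ$ that is positive in the interior. Stability means that $\cJ\zeta\leq0$.

\begin{prop}\label{TwoPointProp}
There is a constant $c\geq0$ with $\max\set{v,0}=c\,\zeta$.
\end{prop}

Two lemmas prepare the proof.

\begin{lem}\label{SupportLem}
Suppose $p'\in M'$ maximizes a nonzero horizontal linear function on its horizontal section. Then $T_{p'}M'$ is not horizontal.
\end{lem}

\begin{proof}
We may assume $p'$ is an interior point. If the tangent plane were horizontal, then $M'$ would locally be the graph of a function $u$ with vanishing gradient at $p'$. By maximality, $u-z(p')$ has no zeros on an open half-ball centered at $p'$. This contradicts the Hopf lemma.
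\end{proof}

\begin{lem}\label{BarrierLem}
Suppose $v(p)>0$ and the maximum is attained at $p'$. Then there is a smooth function $\Psi\leq v$ near $p$ with $\Psi(p)=v(p)$ and $\cJ\Psi(p)\geq0$. The last inequality is strict if the horizontal section of $M$ has nonzero mean curvature at $p$ and $T_{p'}M'\neq T_pM$.
\end{lem}

\begin{proof}
Both points are interior, and $\nu(p)$ is not vertical. Write $\nu(p)=s\theta+r\mathbf e_z$, where $\theta$ is a horizontal unit vector and $s>0$. By Lemma \ref{SupportLem} and maximality, $M'$ has a unit normal $\nu'=s'\theta+r'\mathbf e_z$ at $p'$ with $s'>0$. Let $e_1,\ldots,e_{n-1}$ be an orthonormal basis of the horizontal vectors orthogonal to $\theta$. Complete it to orthonormal bases of $T_pM$ and $T_{p'}M'$ by
$$
e_n=-r\theta+s\mathbf e_z,\qquad e_n'=-r'\theta+s'\mathbf e_z.
$$
Put $\lambda=s/s'$ and let $\sigma=\pm1$. The height $z$ is part of a coordinate system on both hypersurfaces. Hence there is a smooth map $Y$ from a neighborhood of $p$ in $M$ to $M'$ with $z\circ Y=z$, $Y(p)=p'$ and
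$$
dY_p(e_i)=\sigma\lambda e_i\quad(i<n),\qquad dY_p(e_n)=\lambda e_n'.
$$
Set $\Psi=(Y-\mathbf x)\cdot\nu$, where $\mathbf x$ is the position vector. Then $\Psi\leq v$, with equality at $p$. Since $\Delta_M\mathbf x=0$, $\operatorname{tr}A=0$ and $\cJ\nu=0$, we have at $p$
$$
\cJ\Psi=\Delta_MY\cdot\nu+2\sum_{i=1}^ndY(e_i)\cdot d\nu(e_i).
$$

The vector $\Delta_MY$ is horizontal, because $z\circ Y=z$ is harmonic. It is orthogonal to $\nu'$, because $dY_p$ is conformal and $M'$ is minimal. So it is orthogonal to $\theta$, and hence to $\nu$. Next, $e'_n$ lies in the span of $e_n$ and $\nu$, and $e_n'\cdot e_n=\nu'\cdot\nu$. Using $\operatorname{tr}A=0$ again gives
$$
\cJ\Psi(p)=2\lambda\,(\nu\cdot\nu'-\sigma)\,A(e_n,e_n).
$$
Choose $\sigma=1$ if $A(e_n,e_n)\leq0$, and $\sigma=-1$ otherwise. Then the right side is nonnegative. It is positive if $|\nu\cdot\nu'|<1$ and $A(e_n,e_n)\neq0$. Finally, $A(e_n,e_n)$ is $-s$ times the mean curvature of the section.
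\end{proof}

\begin{proof}[Proof of Proposition \ref{TwoPointProp}]
Write $v_+=\max\set{v,0}$. Let $B$ be a small closed ball in the interior of $M$, and let $c_B=\max_B(v_+/\zeta)$. The first Dirichlet eigenvalue of $-\cJ$ on $M\setminus B$ is strictly positive. So there is a smooth function $\psi>0$ on the closure of $M\setminus B$ with $\cJ\psi<0$.

Suppose $v-c_B\zeta$ is positive somewhere. It is nonpositive on $B\cup\partial M$, so $(v-c_B\zeta)/\psi$ attains a positive maximum $c'$ at an interior point $p$ of $M\setminus B$. There $v(p)>0$, and the function $\Psi$ of Lemma \ref{BarrierLem} touches $c_B\zeta+c'\psi$ from below. Hence
$$
0\leq\cJ\Psi(p)\leq c_B\cJ\zeta(p)+c'\cJ\psi(p)<0,
$$
which is absurd. Thus $v_+/\zeta\leq c_B$ throughout the interior of $M$. Shrink $B$ to an arbitrary interior point and use upper semicontinuity. This shows that $v_+/\zeta$ attains its supremum at every interior point.
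\end{proof}

\section{Proofs of the main theorems}\label{ProofSec}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Take $m=g+1$, and take $L$ so large that Proposition \ref{LongProp} holds for every nonempty $\Lambda\subset\set{1,\ldots,m}$. The curves $\alpha,\beta_1,\beta_2$ are convex and do not depend on $\Lambda$. The line $x=-\frac1{10}$ separates $\beta_1$ from $\beta_2$.

When $\Lambda=\set{1,\ldots,m}$ we have $f_\Lambda=0$, so (1) follows from Lemma \ref{RegLem}(2) and Proposition \ref{LongProp}. In general, let $E_\Lambda$ be the greatest minimizer for \eqref{LongData}. Its surface misses $\spt f_\Lambda$, so it is a stable minimal surface. It is connected and has genus $|\Lambda|-1$. By Proposition \ref{OrderProp} and the position of the points $p_i$, we have $E_\Lambda\subset E_{\Lambda'}$ if and only if $\Lambda\subset\Lambda'$. In particular the surfaces are distinct, which proves (2).

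Finally, keep $L$ and $f_\Lambda$ fixed, and let planar curves converge smoothly to $\alpha,\beta_1,\beta_2$. By Lemma \ref{RegLem}(3), any minimizers for them subconverge smoothly to a minimizer for \eqref{LongData}. The conclusions of Proposition \ref{LongProp} therefore hold for all nearby curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CircleThm}]
Take $h$ and $d$ as in Proposition \ref{CircleProp}, and let $\alpha=\partial D^+\times\set{h}$. By Lemma \ref{RegLem}, an area-minimizing surface is $M_E$ for a minimizer $E$. All the $\beta_j$ lie in one component of $M_E$. If this component did not contain $\alpha$, it would be a compact connected planar surface bounded by the $\beta_j$, and there is no such surface. So $M_E$ is connected.

Let $N$ be the closure of $\hat E\cap\set{-1<z<h+1}$. Its boundary is $M_E$ with $k+1$ disks attached. By Alexander duality, the genus of $M_E$ equals the first Betti number of $N$. By Proposition \ref{CircleProp}(1), $N$ contains the segments $\set{a_j}\times[0,h]$ and misses the vertical lines through the $b_j$.

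For $1\leq j<k$, form a loop $\gamma_j$ in $N$ as follows. Descend the segment over $a_j$, and cross $\bar B_j\times\set{0}$ to the path of Proposition \ref{CircleProp}(2). Follow that path, and cross $\bar B_{j+1}\times\set{0}$ to $a_{j+1}$. Then ascend, and return along a straight segment in $D^+\times\set{h}$.

Project $\gamma_j$ to the $(x,y)$-plane. Only its last segment can meet the ray $\set{x=x_i,\ y\geq\frac14}$. It crosses this ray once if $i=j$ and misses it otherwise. So $\gamma_j$ has linking number $\pm\delta_{ij}$ with the vertical line through $b_i$. The $k-1$ loops are thus independent in $H_1(N;\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TwoThm}]
First take $M'=M$. Let $p$ maximize a nonzero horizontal linear function on an interior section. By Lemma \ref{SupportLem} the section is regular at $p$, and the horizontal part of $\nu(p)$ points in the direction in which that function increases. So $v(p)=0$. Proposition \ref{TwoPointProp} then gives $v\leq0$ everywhere.

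Thus each section lies on one side of its tangent hyperplane at each of its regular points. The regular points are dense in the section. Indeed, a level set of the nonconstant harmonic function $z$ locally separates $M$, while its critical points have codimension at least two. Passing to limits, every point of the section lies on a supporting hyperplane. By Lemma \ref{SupportLem}, every point is regular. So each section is the boundary of a smooth convex body, which proves (1).

Now let $M'$ be arbitrary. For horizontal unit vectors $\theta$, let $H(\theta,z)$ and $H'(\theta,z)$ be the support functions of the sections of $M$ and $M'$. In the notation of Lemma \ref{BarrierLem}, part (1) gives
$$
v(p)=s\,\big(H'(\theta,z(p))-H(\theta,z(p))\big).
$$
So (2) follows once we show that $c=0$ in Proposition \ref{TwoPointProp}.

Suppose $c>0$, so that $v=c\zeta$. At every interior point, the function $\Psi$ of Lemma \ref{BarrierLem} touches $c\zeta$ from below, and hence $\cJ\Psi(p)\leq0$. It follows that $T_{p'}M'=T_pM$ wherever the section of $M$ has nonzero mean curvature. By Sard's theorem for the Gauss maps of the sections, this covers almost every $(\theta,z)$.

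The points that realize the support functions form compact sets on which the tangent planes are not horizontal. Thus $H$ and $H'$ are Lipschitz in $z$, and where they are differentiable their derivatives are $-r/s$ and $-r'/s'$. These agree almost everywhere. As $H=H'$ at $z=0$, we obtain $H=H'$. Then $v=0$, contradicting $c>0$. This proves (2).

Finally, if $M'$ is also embedded and stable, then each of $M$ and $M'$ encloses the other, so they coincide.
\end{proof}

\end{document}
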